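\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Classification and rigidity of shrinkers for the harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the equivariant shrinkers of the harmonic map flow from $\R^d$ into spheres, for every $d\geq 3$ and every eigenmap: there is exactly one for each positive number of equator crossings below the Morse index of the equator map, and there are no others. Without any symmetry assumption, we prove that shrinkers of spectral index one do not exist for $d\geq 7$, while for $3\leq d\leq 6$ there is exactly one, which is linearly stable.
\end{abstract}
\maketitle

The subject of this note is self-similar blowup for the harmonic map flow
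\begin{equation}\label{flow}
 u_t=\Delta u+|\nabla u|^2u\,,
\end{equation}
where $u(t,\cdot)$ maps $\R^d$ into $S^m\subset\R^{m+1}$ and $d\geq3$. A map $u(t,x)=U(x/\sqrt{-t})$ solves Eq.\eqref{flow} for $t<0$ if and only if
\begin{equation}\label{eqU}
 LU+|\nabla U|^2U=0\,,\qquad L=\Delta-\tfrac12\,x\cdot\nabla\,.
\end{equation}
By a \emph{shrinker} we mean a smooth nonconstant solution of Eq.\eqref{eqU} with bounded gradient. The gradient bound says that the blowup is of type~I.

We look first at equivariant maps. Let $\Phi:S^{d-1}\to S^{m-1}$ be an eigenmap of degree $k\geq1$, that is, a map whose components are spherical harmonics of degree $k$. The ansatz (with $y=|x|$)
\begin{equation}\label{ansatz}
 U(x)=\bigl(\Phi(x/y)\sin f(y),\,\cos f(y)\bigr)
\end{equation}
turns Eq.\eqref{eqU} into
\begin{equation}\label{eqf}
 f''+\left(\frac{d-1}{y}-\frac y2\right)f'-\frac{\lambda}{2y^2}\,\sin(2f)=0\,,\qquad \lambda=k(k+d-2)\,,
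\end{equation}
and shrinkers correspond to solutions for which
\begin{equation}\label{bc0}
 f(y)=ay^k+o(y^k)\quad\text{as } y\to0\,,\qquad a>0\,,
\end{equation}
and
\begin{equation}\label{bcinf}
 f(y)\ \text{ is bounded as } y\to\infty\,.
\end{equation}
The corotational case is $k=1$, $\Phi=\mathrm{id}$, $m=d$. In this case Fan \cite{fan} found infinitely many solutions for $3\leq d\leq6$, and Bizo\'n and Wasserman \cite{bw} proved that there are none for $d\geq7$. Existence results for higher eigenmaps go back to Gastel \cite{g}. Biernat and Bizo\'n \cite{bb} observed that the linearization about a corotational shrinker with $n$ crossings of $\pi/2$ has $n-1$ eigenvalues below $-1$. They found numerically, but could not prove, that it has none in $(-1,0]$. For $n=1$, a shrinker with this property was constructed with computer assistance by Biernat and Donninger \cite{bd} for $d=3$, and recently by Angerer, Kistner and Sch\"orkhuber \cite{aks} for $3\leq d\leq6$. We know of no proof of this property for $n\geq2$, and no proof that a shrinker is determined by $n$.

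\begin{rem}\label{rembc}
Let us explain the conditions \eqref{bc0} and \eqref{bcinf}. Continuity of $U$ forces $f(0)\in\pi\mathbb Z$, and a nonzero solution which vanishes at the regular singular point $y=0$ is asymptotic to a nonzero multiple of $y^k$. The symmetries $f\to f+\pi$ and $f\to-f$, which come from isometries of the target, then lead to \eqref{bc0}. Conversely, \eqref{bc0} makes $U$ Lipschitz near the origin, hence smooth by elliptic regularity. Next, put $\rho=y^{d-1}e^{-y^2/4}$. By Eq.\eqref{eqf}, $(\rho f')'$ is integrable at infinity, so $\rho f'$ has a limit. If either $f$ or $f'$ is bounded, this limit must be zero, and then
\begin{equation}\label{tail}
 \rho(y)f'(y)=-\frac\lambda2\int_y^\infty\frac{\rho(s)}{s^2}\,\sin(2f(s))\,ds\,.
\end{equation}
Hence $f'=O(y^{-3})$, the limit $f(\infty)$ exists, and $y^3f'\to-\lambda\sin(2f(\infty))$. Thus \eqref{bcinf} is equivalent to the gradient bound, and also to the condition at infinity used in \cite{bw}.
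\end{rem}

The number of shrinkers is governed by the Morse index $\nu$ of the equator map $f=\pi/2$. As we recall in the proof below (see also \cite{b}),
\begin{equation}\label{nu}
 \nu=\begin{cases}\infty&\text{if }4\lambda>(d-2)^2,\\ \lceil\gamma/2\rceil&\text{if }4\lambda<(d-2)^2,\end{cases}
 \qquad \gamma=\frac{d-2-\sqrt{(d-2)^2-4\lambda}}{2}\,.
\end{equation}
The first case is $d<2+(2+2\sqrt2)k$, and equality does not occur for integer $d$ and $k$. Our first result describes all solutions.

\begin{theorem}\label{thm1}
Let $d\geq3$ and $k\geq1$. For each integer $n$ with $1\leq n<\nu$, equation \eqref{eqf} has exactly one solution $f_n$ which satisfies \eqref{bc0} and \eqref{bcinf} and crosses $\pi/2$ exactly $n$ times. No other solution satisfies \eqref{bc0} and \eqref{bcinf}. Moreover, $0<f_n<\pi$ for $y>0$, and the linearized operator
\[
 -\frac1\rho\,\partial_y(\rho\,\partial_y)+\frac{\lambda}{y^2}\cos(2f_n)
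\]
has trivial kernel and exactly $n$ negative eigenvalues, the largest of which is $-1$.
\end{theorem}

Since $\gamma$ is the smaller root of $\gamma^2-(d-2)\gamma+\lambda$, we have $\gamma>k$ whenever it is real, and $\gamma\leq2$ if $k=1$ and $d\geq7$. So the list is empty precisely when $k=1$ and $d\geq7$, which is the theorem of \cite{bw}. For $k=2$, to take another example, there are infinitely many shrinkers if $d\leq11$ and exactly one if $d\geq12$.

The proof combines two observations. One is that $yf'$ is an eigenfunction of the linearized operator; this is used in \cite{bb} and underlies the argument of \cite{bw}. The other is the first inequality in \eqref{sub} below, a classical tool for sublinear equations (see e.g.\ \cite{ber}). They bound the Morse index from opposite sides, and the two bounds agree. This fixes the direction in which the shooting argument passes through each shrinker.

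\begin{proof}
We put $\theta=\pi/2-f$ and write Eq.\eqref{eqf} in a form which will also serve for the Yang-Mills flow:
\begin{equation}\label{eqth}
 (\rho\theta')'+\frac{\rho}{y^2}\,N(\theta)=0\,,\qquad \rho=y^{D-1}e^{-y^2/4}\,.
\end{equation}
Here $D=d$ and $N(\theta)=\frac\lambda2\sin(2\theta)$. Let $b=\pi/2$ and $F(\theta)=\int_0^\theta N$. We use only the following facts: $D>2$; $N$ is smooth and odd; $N'(0)=\lambda$, $N(b)=0$ and $N'(b)=-k(k+D-2)$; $F\leq F(b)$ on $\R$; $N>0$ on $(0,b)$; and
\begin{equation}\label{sub}
 N'(\theta)<\frac{N(\theta)}{\theta}<\lambda\qquad\text{for }0<|\theta|<b\,.
\end{equation}
The numbers $\nu$ and $\gamma$ are given by \eqref{nu} with $D$ in place of $d$.

We need some linear theory. For a bounded continuous function $p$ on $[0,\infty)$ let
\[
 Q_p(v)=\int_0^\infty\Bigl(v'^2-\frac{p}{y^2}\,v^2\Bigr)\rho\,dy\,,\qquad H_p=-\frac1\rho\,\partial_y(\rho\,\partial_y)-\frac p{y^2}\,.
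\]
By Hardy's inequality $Q_p$ is continuous on the weighted Sobolev space $H^1_\rho$, in which $C_c^\infty(0,\infty)$ is dense. Suppose that $p(y)=p(0)+O(y)$ with $p(0)\leq0$. Then $Q_p$ defines a self-adjoint realization of $H_p$ with discrete simple spectrum $\mu_1(p)<\mu_2(p)<\cdots$. The Sturm oscillation theorem \cite{weid} says that the $j$-th eigenfunction has $j-1$ zeros in $(0,\infty)$. It also says that the number of negative eigenvalues equals the number of zeros in $(0,\infty)$ of a nontrivial solution of $H_pv=0$ which is bounded near the origin.

The equator corresponds to $p\equiv\lambda$. If $4\lambda<(D-2)^2$, then $Q_\lambda$ is closed on $H^1_\rho$. The functions $y^{-\gamma}L_j^{(D/2-1-\gamma)}(y^2/4)$, $j\geq0$, where $L_j^{(\alpha)}$ are the Laguerre polynomials, form a complete set of eigenfunctions, with eigenvalues $j-\gamma/2$. Hence $Q_\lambda$ has index $\nu$. Restrict the eigenfunction with $j=\nu-1$ to each of its $\nu$ nodal intervals and approximate. This gives $\nu$ functions in $C_c^\infty(0,\infty)$, supported in disjoint compact intervals, on which $Q_\lambda<0$. If $4\lambda>(D-2)^2$, there are infinitely many such functions: take one which violates Hardy's inequality with constant $\lambda$ and rescale it towards the origin.

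\emph{Step 1: local solutions.} Replace $e^{-y^2/4}$ in \eqref{eqth} by $e^{-\varepsilon y^2/4}$ and put $\theta=b-y^k\psi$. Then
\[
 \psi''+\Bigl(\frac{D+2k-1}{y}-\frac{\varepsilon y}2\Bigr)\psi'=\frac{\varepsilon k}{2}\,\psi+\frac{\widetilde N(y^k\psi)}{y^{k+2}}\,,
\]
where $\widetilde N(\phi)=N(b-\phi)+N'(b)\phi=O(\phi^2)$. The usual contraction argument gives a unique local solution with $\psi(0)=a$, which depends in a $C^1$ manner on $(a,\varepsilon)\in\R^2$. We denote by $\theta_a$ the resulting solution for $\varepsilon=1$. For $a>0$, the rescaled function $\theta_a(a^{-1/k}y)$ is the solution with parameters $(1,a^{-2/k})$. Along solutions of Eq.\eqref{eqth},
\begin{equation}\label{W}
 W=\tfrac12(y\theta')^2+F(\theta)\qquad\text{satisfies}\qquad yW'=\Bigl(\frac{y^2}2-D+2\Bigr)(y\theta')^2\,.
\end{equation}
So for a nonconstant solution $W$ is strictly decreasing up to $y_*=\sqrt{2D-4}$ and strictly increasing afterwards.

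Call $\theta_a$, with $a>0$, a \emph{profile} if it is global and bounded. As in \eqref{tail}, a profile satisfies $\theta'=O(y^{-3})$ and has a limit $\theta(\infty)$. Since $W(0)=F(b)$ and $W(\infty)=F(\theta(\infty))\leq F(b)$, we get $W<F(b)$, and therefore $|\theta|<b$, for all $y>0$. Also $F(\theta(\infty))>W(y_*)\geq0$, so $\theta(\infty)\neq0$. In particular a profile has finitely many zeros, all simple.

\emph{Step 2: the spectrum.} Let $\theta$ be a profile with $n$ zeros. Put $p_0=N'(\theta)$ and $p_1=N(\theta)/\theta$, extended continuously across the zeros. Eq.\eqref{eqth} reads $H_{p_1}\theta=0$, and $\theta\in H^1_\rho$, so $\mu_{n+1}(p_1)=0$. By \eqref{sub}, $p_0<p_1<\lambda$ almost everywhere. The min-max principle now gives
\begin{equation}\label{upper}
 \mu_{n+1}(p_0)>0\qquad\text{and}\qquad \nu\geq n+1\,.
\end{equation}
On the other hand, differentiating Eq.\eqref{eqth} shows that $w=y\theta'$ satisfies $H_{p_0}w=-w$. The behavior of $\theta$ at the endpoints and Eq.\eqref{eqth} give $w\in H^1_\rho$. By Rolle's theorem $w$ has at least $n-1$ zeros, so $-1=\mu_j(p_0)$ for some $j\geq\max(n,1)$. By \eqref{upper}, $j\leq n$. Hence $n\geq1$ and
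\begin{equation}\label{gap}
 \mu_n(p_0)=-1<0<\mu_{n+1}(p_0)\,,
\end{equation}
which is the spectral assertion of the theorem.

\emph{Step 3: passing through a profile.} For $a>0$ let $y_a\in(0,\infty]$ be the first positive point at which $|\theta_a|=b$, and let $Z(a)$ be the number of zeros of $\theta_a$ in $(0,y_a)$. By Step~1, $\theta_a$ is a profile if and only if $y_a=\infty$. If $y_a<\infty$, then $\theta_a'(y_a)\neq0$, because $\pm b$ are constant solutions. Hence the set of such $a$ is open, and $Z$ is locally constant on it.

Let $\theta_*=\theta_{a_*}$ be either a profile with $n$ zeros, or the constant $b$ (in which case $a_*=0$ and $n=0$). We claim that for positive $a\neq a_*$ close to $a_*$ we have $y_a<\infty$ and
\begin{equation}\label{jump}
 Z(a)=n\quad\text{if }a<a_*\,,\qquad Z(a)=n+1\quad\text{if }a>a_*\,.
\end{equation}
The operator $H_{p_0}$ with $p_0=N'(\theta_*)$ has $n$ negative eigenvalues and trivial kernel. This is \eqref{gap} if $a_*>0$, and it follows from $N'(b)<0$ if $a_*=0$. The function $v=\partial_a\theta_a|_{a=a_*}$ solves $H_{p_0}v=0$, and $v\sim-y^k$ at the origin, so it has exactly $n$ zeros. Thus $\theta_*$ and $-v$ both have the sign $\sigma=(-1)^n$ for large $y$. Let $M=\max_{[-b,b]}|N'|$, and choose $R_0$ so that for $y\geq R_0$
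\begin{equation}\label{R0}
 \sigma v<0\,,\qquad |\theta_*'|<\sigma\theta_*\,,\qquad \frac y2-\frac{D-1}y-1-\frac M{y^2}>0\,.
\end{equation}
There is $R\geq R_0$ with $v'(R)/v(R)>1$. Otherwise $v=O(e^y)$, and the argument leading to \eqref{tail} gives $v'=O(e^y)$. Then $v\in H^1_\rho$ would lie in the kernel of $H_{p_0}$.

Now take $a$ close to $a_*$. By $C^1$ dependence, $y_a>R$ and $\theta_a$ has $n$ zeros in $(0,R]$. (If $a_*=0$, use that $\psi/a\to-v/y^k>0$ uniformly on $[0,R]$.) For the same reason, the difference $\delta=\theta_a-\theta_*$ satisfies $\delta'(R)/\delta(R)>1$, and $\sigma\delta(R)$ has the sign of $a_*-a$. On $[R,y_a)$ we have $H_p\delta=0$ for some $p$ with $|p|\leq M$, so $z=\delta'/\delta$ obeys
\[
 z'=-z^2+\Bigl(\frac y2-\frac{D-1}y\Bigr)z-\frac p{y^2}\,.
\]
By \eqref{R0}, $z'>0$ wherever $z=1$. Therefore $z>1$ on $[R,y_a)$, and $\delta$ keeps its sign and grows exponentially. As $|\delta|\leq2b$ there, $y_a$ is finite.

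If $a<a_*$, then $\sigma\theta_a>\sigma\theta_*>0$ on $[R,y_a)$, and there are no further zeros. If $a>a_*$, then $\sigma\theta_a<\sigma\theta_*\leq b$ on $[R,y_a]$, so $\sigma\theta_a(y_a)=-b$ and $\theta_a$ vanishes somewhere in $(R,y_a)$. At any such zero $\delta=-\theta_*$, whence
\[
 \sigma\theta_a'=\sigma\theta_*'-z\,\sigma\theta_*<0\,.
\]
So there is only one such zero, and \eqref{jump} is proved.

It follows that the parameters of the profiles do not accumulate in $[0,\infty)$. We list them as $a_1<a_2<\cdots$; the list may be empty, finite or infinite. By \eqref{jump} with $a_*=0$, we have $Z=1$ for small $a$, and by induction $\theta_{a_n}$ has exactly $n$ zeros. Hence there is at most one profile for each $n$, and $n<\nu$ by \eqref{upper}. If the list has finite length $n_*\geq0$, then $Z(a)=n_*+1$ for all large $a$. To finish, it suffices to show that $Z(a)\geq j$ for large $a$, for every finite $j\leq\nu$.

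\emph{Step 4: large $a$.} Let $\vartheta$ be the solution from Step~1 with parameters $(a,\varepsilon)=(1,0)$. In the variable $\log y$ it solves an autonomous equation with constant friction $D-2>0$. Along it $W$ decreases from $F(b)$, so $|\vartheta|<b$, and $W\to0$ by LaSalle's invariance principle. Given $\eta>0$, choose $y_0$ such that $W(y_0)<\eta$ for $\vartheta$. By rescaling and continuous dependence, $W(a^{-1/k}y_0)<\eta$ for $\theta_a$ when $a$ is large. Since $W$ decreases up to $y_*$, we have $y_a>y_*$ and $W(y_*)<\eta$. Thus $\theta_a(y_*)$ and $\theta_a'(y_*)$ tend to zero as $a\to\infty$. Consequently $\theta_a\to0$ locally uniformly on $(0,\infty)$, and $y_a\to\infty$.

Take $j$ test functions $\chi_i$, supported in disjoint compact intervals $I_i\subset(0,\infty)$, with $Q_\lambda(\chi_i)<0$. For large $a$ these intervals lie in $(0,y_a)$, and $Q_p(\chi_i)<0$ for $p=N(\theta_a)/\theta_a$. If $\theta_a$ had no zero in $I_i$, integration by parts would give
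\[
 Q_p(\chi_i)=\int_{I_i}\theta_a^2\,\bigl((\chi_i/\theta_a)'\bigr)^2\rho\,dy\geq0\,.
\]
So $\theta_a$ vanishes in every $I_i$, and $Z(a)\geq j$.
\end{proof}

We now drop the ansatz \eqref{ansatz}. Let $U:\R^d\to S^m$ be any shrinker and put $V=|\nabla U|^2$. Until the end of the proof of Theorem~\ref{thm3}, integrals and function spaces on $\R^d$ refer to the measure $e^{-|x|^2/4}dx$. The operator
\[
 A=-L-V\,,\qquad\text{with quadratic form}\qquad Q(\varphi)=\int\bigl(|\nabla\varphi|^2-V\varphi^2\bigr)\,,
\]
is self-adjoint with compact resolvent, and the components of $U$ lie in its kernel. Following \cite{k,ks}, we call the number of its negative eigenvalues the \emph{spectral index} of $U$. It is at least one, since $Q(1)<0$.

We let $A$ and $Q$ act on $\R^{m+1}$-valued functions componentwise. The restriction of $Q$ to fields $\xi$ with $\xi\cdot U=0$ is the second variation of the energy $\int|\nabla U|^2$. The associated Jacobi operator $J$ is the tangential part of $A$, and the number of its negative eigenvalues is the Morse index $\ind U$. The spectral index is thus the number of unstable modes which $U$ acquires when $S^m$ is embedded as an equator in $S^{m+1}$.

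For $3\leq d\leq6$ let $U_1:\R^d\to S^d$ be the corotational shrinker with profile $f_1$. Among all shrinkers, those with the least possible spectral index exhibit the threshold of \cite{bw}.

\begin{theorem}\label{thm2}
Let $d\geq3$. A shrinker $U:\R^d\to S^m$ has spectral index one if and only if $d\leq6$ and $U$ is $U_1$ followed by a totally geodesic isometric embedding of $S^d$ into $S^m$. In particular, for $d\geq7$ there is no shrinker of spectral index one into any sphere.
\end{theorem}

The idea is that spectral index one leaves room for only $m+1$ unstable directions. Almost all of them are taken up by the conformal fields of the target, whose instability is classical \cite{l} (see \cite{bks} for shrinkers), and this forces $V$ to be invariant under rotations. Relations between the two indices are studied in \cite{k} for harmonic maps from surfaces.

\begin{proof}
Suppose that $U$ has spectral index one. Shrinking the target if necessary, we assume that the components of $U$ are linearly independent. The lowest eigenvalue of $A$ is simple, with an eigenfunction $\varphi_0>0$. For $\varphi$ orthogonal to $\varphi_0$ we have $Q(\varphi)\geq0$, with equality only if $A\varphi=0$.

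\emph{Step 1: a dimension count.} Let $X_-$ be the sum of the negative eigenspaces of $J$, let $X_0=\ker J$, and let $X_{00}=\{\xi\in X_0:A\xi=0\}$. Consider the linear map
\[
 \beta:X_-\oplus X_0\to\R^{m+1}\,,\qquad\beta(\xi)=\int\varphi_0\,\xi\,.
\]
It vanishes on $X_{00}$. Conversely, if $\beta(\xi)=0$, then $Q(\xi)\geq0$, with equality only if $A\xi=0$. But on $X_-\oplus X_0$ we have $Q(\xi)\leq0$, with equality only if $\xi\in X_0$. Hence $\ker\beta=X_{00}$, and
\begin{equation}\label{count}
 \ind U+\dim(X_0/X_{00})\leq m+1\,.
\end{equation}

\emph{Step 2: lower bounds on the Morse index.} Let $\Lambda=x\cdot\nabla$, and let $\Omega\in\mathfrak{so}(d)$ be an infinitesimal rotation of $\R^d$, viewed as a differential operator. Differentiating Eq.\eqref{eqU} we get
\begin{equation}\label{modes}
\begin{gathered}
 A\,\partial_iU=-\tfrac12\,\partial_iU+(\partial_iV)U\,,\qquad A\,\Lambda U=-\Lambda U+(\Lambda V+2V)U\,,\\
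 A\,\Omega U=(\Omega V)U\,.
\end{gathered}
\end{equation}
Since $\Delta U=O(1+|x|)$, interior elliptic estimates show that $\partial_iU$, $\Lambda U$ and $\Omega U$ belong to $H^1$, even after multiplication by polynomials. They are tangent to the sphere, so they are eigenfields of $J$ (or zero), with eigenvalues $-\frac12$, $-1$ and $0$ respectively. Moreover $\Lambda U\neq0$, because $U$ is continuous at the origin and nonconstant.

The fields $\partial_iU$ are linearly independent. Otherwise, after a rotation, $U$ does not depend on $x_1$. Some nonzero component $\varphi$ of $\Lambda U$ satisfies $Q(\varphi)\leq-\int\varphi^2$, and then
\[
 Q(x_1\varphi)=2Q(\varphi)+\int\varphi^2<0\,.
\]
As $\varphi$ and $x_1\varphi$ are $Q$-orthogonal by parity, the spectral index would be at least two. Thus $\ind U\geq d+1$, and \eqref{count} gives $m\geq d\geq3$.

For $c\in\R^{m+1}$ consider the tangent field $\xi_c=c-(c\cdot U)U$. Eq.\eqref{eqU} gives $\int|\nabla(c\cdot U)|^2=\int V(c\cdot U)^2$, and from this
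\[
 Q(\xi_c)=3\int V(c\cdot U)^2-|c|^2\int V\,.
\]
The quadratic form $c\mapsto\int V(c\cdot U)^2$ has trace $\int V$. It is positive definite: if it vanishes at $c$, then $c\cdot U$ is constant and $V(c\cdot U)=0$, so $c\cdot U=0$ and $c=0$. It has $m+1\geq4$ eigenvalues, so at most two of them are $\geq\frac13\int V$. Therefore $\ind U\geq m-1$, and
\begin{equation}\label{two}
 \dim(X_0/X_{00})\leq2\,.
\end{equation}

\emph{Step 3: $V$ is radial.} Let $G\subset SO(d)$ be the closed subgroup which preserves $V$. By \eqref{modes}, the kernel of the map $\mathfrak{so}(d)\to X_0/X_{00}$, $\Omega\mapsto\Omega U$, is the Lie algebra of $G$. So $SO(d)/G$ has dimension at most two, by \eqref{two}. This space carries an invariant metric, whose isometry group has dimension at most three. Hence $G$ contains a normal subgroup of $SO(d)$ of codimension at most three. If $d\geq5$, then $\mathfrak{so}(d)$ is simple and $G=SO(d)$. If $d=4$, then $G$ contains one of the two $SU(2)$ factors, which acts transitively on $S^3$. In both cases $V$ is radial.

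For $d=3$, and again in Step~4, we use the following observation.
\begin{itemize}
\item[$(*)$] If $V$ is even in $x_1$, then the elements of $\ker A$ which are odd in $x_1$ form a space of dimension at most one, and a nonzero one has no zeros in $\{x_1>0\}$.
\end{itemize}
Indeed, $\varphi_0$ is even, so $Q\geq0$ on odd functions. An odd element of $\ker A$ is therefore a ground state of the Dirichlet problem in the half-space.

Let $d=3$ and suppose that $V$ is not radial. As $\mathfrak{so}(3)$ has no two-dimensional subalgebra, $\dim G=1$. We may assume that $V$, and hence $\varphi_0$, is independent of the angle $\alpha$ in cylindrical coordinates $(r,\alpha,x_3)$. Put $\Omega_i=x_i\partial_3-x_3\partial_i$. The fields $\partial_1U$, $\partial_2U$, $\Omega_1U$, $\Omega_2U$ are linearly independent modulo $X_{00}$, so their images under $\beta$ span a space of dimension four.

Now expand $U$ in a Fourier series in $\alpha$. Each term lies in $\ker A$, so by $(*)$ the term of frequency one has the form
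\[
 h(r,x_3)\,(c_1\cos\alpha+c_2\sin\alpha)\,,
\]
with a scalar function $h$ and $c_1,c_2\in\R^{m+1}$. Each of the operators $\partial_1,\partial_2,\Omega_1,\Omega_2$ shifts frequencies by $\pm1$, and $\beta$ sees only frequency zero. Hence the four images lie in the span of $c_1$ and $c_2$, a contradiction.

\emph{Step 4: $U$ is corotational.} Since $V$ is radial, $\ker A$ is spanned by products $h_\ell(y)Y_\ell(x/y)$, where $Y_\ell$ is an arbitrary spherical harmonic of degree $\ell$. For each $\ell$ there is at most one radial factor $h_\ell$ up to a constant, by regularity at the origin. Applying $(*)$ with $Y_\ell$ the restriction of $\operatorname{Im}(x_2+ix_1)^\ell$, we see that degrees $\ell\geq2$ do not occur and that $h_1$, if present, has no zeros for $y>0$. Thus
\[
 U(x)=h_1(y)\,Bx/y+h_0(y)\,c
\]
for a linear map $B:\R^d\to\R^{m+1}$ and a vector $c$. The $m+1\geq d+1$ components of $U$ are independent, so $m=d$, the matrix $(B,c)$ is invertible, and neither $h_0$ nor $h_1$ vanishes identically. Comparing $|U|^2=1$ at $x$ and $-x$ shows that $c$ is orthogonal to the range of $B$, and then that $|Bx|/|x|$ is constant.

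So, after an isometry of $S^d$, the map $U$ has the form \eqref{ansatz} with $\Phi=\mathrm{id}$. By Remark~\ref{rembc} and Theorem~\ref{thm1}, $d\leq6$ and $f=f_n$ for some $n$. The radial function $\cos f_n$ lies in $\ker A$ and has $n$ zeros, so $A$ has $n$ negative eigenvalues with radial eigenfunctions. Therefore $n=1$.

\emph{Step 5: the converse.} Let $U=U_1$ and decompose $A$ in spherical harmonics. For $\ell=0$ the null function $\cos f_1$ has one zero, so there is exactly one negative eigenvalue. For $\ell=1$ the null function $\sin f_1$ is positive, so the lowest eigenvalue is zero. For $\ell\geq2$ the angular potential is strictly larger, so all eigenvalues are positive. Hence $U_1$ has spectral index one, and $\ker A$ is spanned by its components.
\end{proof}

The stability results of \cite{bd,bds,aks} concern corotational perturbations. The count \eqref{count} gives linear stability under all perturbations. (Results without symmetry have recently been obtained by other methods for explicit blowup solutions of the wave map and Yang-Mills equations \cite{dm,gw}.)

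\begin{theorem}\label{thm3}
Let $3\leq d\leq6$. The only nonpositive eigenvalues of the Jacobi operator of $U_1:\R^d\to S^d$ are $-1$, $-\frac12$ and $0$. The corresponding eigenspaces are spanned by $x\cdot\nabla U_1$, by $\partial_1U_1,\dots,\partial_dU_1$, and by the fields $MU_1$ with $M\in\mathfrak{so}(d+1)$. They come from changing the blowup time, moving the blowup point, and rotating the target.
\end{theorem}

\begin{proof}
Steps 1 and 2 above apply to $U_1$, with $m=d$. From $\ind U_1\geq d+1$ and \eqref{count} we see that $X_-$ is spanned by the listed fields and that $X_0=X_{00}$. By Step~5, $X_{00}$ consists of the fields $MU_1$, where $M$ is a constant matrix such that $MU_1\cdot U_1=0$. The image of $U_1$ contains a hemisphere, so this holds exactly when $M$ is antisymmetric.
\end{proof}

Several comments are in order.

\begin{rem}
A conjecture of Corlette and Wald \cite{cw}, in the form stated in \cite[Remark~2]{bw}, predicts that the functional
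\[
 \mathcal E(f)=\int_0^\infty\Bigl(f'^2+\frac\lambda{y^2}\sin^2\!f\Bigr)\rho\,dy
\]
has, modulo symmetries, exactly $\nu$ critical points with energy below $\mathcal E(\pi/2)$. Theorem~\ref{thm1} proves this for all $d$ and $k$: the critical points are $f=0$ and the $f_n$ with $1\leq n<\nu$. Indeed, multiplying Eq.\eqref{eqth} by $\theta=\pi/2-f_n$ and integrating, we get
\[
 \mathcal E(f_n)-\mathcal E(\pi/2)=\lambda\int_0^\infty\bigl(\theta\sin\theta\cos\theta-\sin^2\theta\bigr)\frac{\rho}{y^2}\,dy<0\,.
\]
There are no singular critical points apart from the equator. To see this, note that finite energy forces $\rho\theta'\to0$ at both endpoints. So \eqref{tail} holds, and $y\theta'$ is bounded near the origin, as are its first two derivatives with respect to $\log y$. By \eqref{W}, $\int_0^1(y\theta')^2\,dy/y<\infty$. It follows that $y\theta'\to0$ and that $\theta$ tends to a zero of $N$ as $y\to0$. If this zero lies in $\pi\mathbb Z$, then $W(0)=0$, and \eqref{W} shows that $\theta$ is constant. Otherwise $f(0)\in\pi\mathbb Z$ and $f$ is regular.
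\end{rem}

\begin{rem}
The profiles constructed in \cite{bd,aks} are monotone, so they coincide with $f_1$. The case $k=n=1$ of Theorem~\ref{thm1} supplies, without a computer, the spectral information on which the nonlinear stability theorems of \cite{bds,aks} rest. We do not prove nonlinear stability under general perturbations here.
\end{rem}

\begin{rem}
The theorem of \cite{bw} becomes false if the symmetry assumption is simply deleted, so some hypothesis like that of Theorem~\ref{thm2} is needed. Trivial counterexamples are obtained by adding dummy variables to $U_1$, but there are also examples which blow up at a single point. Eigenmaps of degree two exist for every $d$ (take a suitably normalized orthogonal basis of spherical harmonics), and each of them carries a shrinker. The target can even be $S^d$: the normalized gradients of Cartan's isoparametric cubics \cite{c} are eigenmaps $S^{d-1}\to S^{d-1}$ of degree two for $d=5,8,14,26$. They give, for instance, infinitely many shrinkers $\R^8\to S^8$.

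It would be desirable to replace the spectral index in Theorem~\ref{thm2} by the Morse index, that is, to show that for $d\geq7$ no shrinker $\R^d\to S^d$ has Morse index $d+1$. We have not been able to decide this.
\end{rem}

\begin{rem}
As in \cite{bw}, the equivariant argument carries over to the Yang-Mills flow on $\R^d$, $d\geq5$. Its spherically symmetric shrinkers are the bounded solutions of
\begin{equation}\label{eqg}
 g''+\left(\frac{d-3}y-\frac y2\right)g'-\frac{d-2}{y^2}\,g(g-1)(g-2)=0
\end{equation}
with
\begin{equation}\label{bcym}
 g(0)=g'(0)=0\,,\qquad g''(0)>0\,.
\end{equation}
Nonexistence for $d\geq10$ is proved in \cite{bw}, where it is also noted that shooting yields infinitely many solutions for $5\leq d\leq9$. We can complete the list.

\begin{theorem}\label{thm4}
Let $5\leq d\leq9$. For each $n\geq1$, equation \eqref{eqg} has exactly one bounded solution $g_n$ which satisfies \eqref{bcym} and crosses $1$ exactly $n$ times. No other bounded solution satisfies \eqref{bcym}. The linearization of \eqref{eqg} at $g_n$ has trivial kernel and exactly $n$ negative eigenvalues, the largest of which is $-1$.
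\end{theorem}

\begin{proof}
The function $\theta=1-g$ solves Eq.\eqref{eqth} with
\[
 D=d-2\,,\qquad N(\theta)=(d-2)\,\theta(1-\theta^2)\,.
\]
All the facts listed after \eqref{eqth} hold with $b=1$, $k=2$ and $\lambda=d-2$. For $5\leq d\leq9$ we have $4\lambda>(D-2)^2$, so $\nu=\infty$, and the proof of Theorem~\ref{thm1} applies.
\end{proof}

In particular, Weinkove's explicit monotone solution \cite{w} is $g_1$, and we recover its spectral stability within the symmetry class \cite{ds,gs}. For $d\geq10$ the same proof gives $\gamma\leq2$ and $\nu=1$, in agreement with \cite{bw}.
\end{rem}

\end{document}
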